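\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\GC}{\mathsf{GC}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\lp}{\text{-loop}}
\newcommand{\tW}{\widetilde W}

\title{Kontsevich graph cohomology in high degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the cohomology of the even Kontsevich graph complex is nonzero in every sufficiently large degree not divisible by $4$, and in infinitely many degrees divisible by $4$. Among the classes are trivalent ones in every loop order $4j+1\geq 13$, so that $\pi_{4j}B\mathrm{Diff}_\partial(D^4)\otimes\Q\neq 0$ for all $j\geq 3$. We also show that the loop order spectral sequence has a nonzero differential on every even page.
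\end{abstract}

\maketitle

\section{Introduction}

The even Kontsevich graph complex $\GC_2$ is spanned by connected simple graphs with at least trivalent vertices and ordered edges. Its differential $\delta$ splits vertices. A graph with $E$ edges and loop order $g$ has degree $k=E-2g$. The cohomology $H^k(\GC_2^{g\lp})$ vanishes unless
\[
0\leq k\leq g-3,
\]
and the top degree $k=g-3$ is that of the trivalent graphs.

The first question about this cohomology is in which degrees it is nonzero. In degree $0$ it is the Grothendieck--Teichm\"uller Lie algebra \cite{grt}, now known to be freely generated by classes $\sigma_3,\sigma_5,\dots$, see \cite{DD}. In degree $3$ there are infinitely many classes \cite{KWZ,Tri}. Computer calculations have found one class in degree $6$ and one in degree $7$ \cite{BW,W11}. We know of no other specific degree in which the literature establishes nonvanishing. The Euler characteristic grows superexponentially \cite{Bor}, but it does not locate the cohomology. Likewise, the bounds that Willwacher deduces from the triconnected graph complex \cite[Section 4]{Tri} involve the degrees $7$ and $11$ only in sums with degree $3$.

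Our main result gives classes in every sufficiently large degree not divisible by $4$, in explicit loop orders.

\begin{thm}\label{thm:main}
We have $H^k(\GC_2^{g\lp})\neq 0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $k\equiv 3 \bmod 4$, $k\geq 3$, and $g-k\geq 3$ is odd.
\item[(ii)] $k\equiv 2 \bmod 4$, $k\geq 10$, and $g-k\geq 3$ is odd.
\item[(iii)] $k\equiv 1 \bmod 4$, $k\geq 29$, and $g=k+7$.
\end{enumerate}
For the remaining residue class the following holds.
\begin{enumerate}
\item[(iv)] If $k\equiv 0\bmod 4$ and $k\geq 80$, then $H^{k-4i}(\GC_2^{(k+3+2i)\lp})\neq 0$ for at least one $i\in\{0,1,2\}$.
\end{enumerate}
\end{thm}

In the first two cases the classes have a simple description. Let $L_m$ be the polygon with $m$ edges. For $m=5,9,13,\dots$ it is a cocycle in the version of the graph complex with bivalent vertices, and hence acts on $H(\GC_2)$ by the Lie bracket.

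\begin{thm}\label{thm:brackets}
Let $b\geq 3$ be odd.
\begin{enumerate}
\item[(i)] For $j\geq 1$ the class $[L_{4j+1},\sigma_b]$ is nonzero if and only if $b\geq 4j+1$.
\item[(ii)] For $1\leq i<j$ the class $[L_{4i+1},[L_{4j+1},\sigma_b]]$ is nonzero if and only if $b\geq 4i+4j-1$.
\end{enumerate}
\end{thm}

The inequalities say precisely that the class lies in the range $k\leq g-3$. Thus these brackets vanish only when their degree forces them to. In section \ref{sec:applications} we draw consequences for the loop order spectral sequence, for diffeomorphisms of discs and for moduli spaces of curves.

The proof evaluates graphs with one vertex removed by a weight system with values in an exterior algebra. The iterated brackets of polygons and the $\sigma_b$ assemble into a Maurer--Cartan element. The weight system turns the Maurer--Cartan equation into a differential equation of Korteweg--de Vries type, whose initial condition involves only the wheel graph in $\sigma_b$. We solve this equation to leading order.

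Several ingredients have predecessors. The weight system is an analogue of Bar-Natan's marked surface map \cite{BN}. It is built from the calculus of odd traces that Barannikov developed for the matrix superalgebra $Q(N)$ \cite{Bar}. For us it is essential that the odd trace of the identity is kept as a free variable. Removing a vertex from a closed graph in order to evaluate it goes back at least to Vogel \cite{Vogel}. For graph cocycles it is used in \cite{grt}, and in \cite{Felder} for the brackets $[\sigma_a,\sigma_b]$. The use of polygons to kill the $\sigma_a$ and their brackets is due to Khoroshkin, Willwacher and \v Zivkovi\'c \cite{KWZ}.

One may ask whether Theorem \ref{thm:brackets} extends to any number of distinct polygons. This would give cohomology in every sufficiently large degree. We do not prove this: for three or more polygons our method only confines a nonzero class to a short range of loop orders. This is the reason for the weaker statement in Theorem \ref{thm:main}(iv).

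\section{Background}
\subsection{The graph complex and its extra differential}
We work over $\Q$. An orientation of a graph is an ordering $e_1\wedge\dots\wedge e_E$ of its edges. Isomorphic oriented graphs are identified, and permuting the edges multiplies a graph by the sign of the permutation. We write $\GC$ for the span of the connected simple graphs with at least trivalent vertices. Graded by $k=E-2g$ it is $\GC_2$, and the word \emph{degree} always refers to $k$. Graded by $E$ it is usually called $\GC_0$. Both gradings give the same parity, which we denote by $|\gamma|$.

We use three operations.
\begin{itemize}
\item The differential $\delta$ sums over all vertices and all unordered partitions of the incident edges into two nonempty parts. It splits the vertex accordingly and joins the two halves by a new edge, which comes first in the ordering. On $\GC$ the terms with a part of size one cancel in pairs, so we may include or omit them.
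\item The operation $\nabla$ sums over all unordered pairs of non-adjacent vertices and joins them by a new edge, which again comes first.
\item The Lie bracket is $[\alpha,\beta]=\alpha\circ\beta-(-1)^{|\alpha||\beta|}\beta\circ\alpha$. Here $\alpha\circ\beta$ sums over all ways of replacing a vertex of $\alpha$ by $\beta$ and reconnecting the incident edges to vertices of $\beta$. The edges of $\alpha$ precede those of $\beta$.
\end{itemize}
Both $\delta$ and $\nabla$ are derivations of the bracket, and
\[
\dd:=\delta+\nabla
\]
squares to zero. Other normalizations in the literature differ from ours by a rescaling of graphs. The operation $\nabla$ raises $g$ by one and lowers $k$ by one, and the bracket is additive in $g$ and $k$.

Let $\GC^{(2)}\supset\GC$ be the version in which bivalent vertices are allowed. In either complex $\mF^g$ denotes the span of the graphs of loop order $\geq g$. Both complexes are finite dimensional for each fixed number of edges.

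\subsection{Results from the literature}\label{sec:known}
We will use the following facts.
\begin{enumerate}
\item[(A)] We have $H^k(\GC_2)=0$ for $k<0$. For each odd $a\geq 3$ there is a $\delta$-cocycle $\sigma_a$ of degree $0$ and loop order $a$ in which the wheel with $a$ spokes has a nonzero coefficient \cite{grt}.
\item[(B)] In loop orders $\geq 2$ the inclusion $(\GC,\delta)\subset(\GC^{(2)},\delta)$ is a quasi-isomorphism. The cohomology of $\GC^{(2)}$ in loop order one is spanned by the $L_{4j+1}$, $j\geq 1$ \cite{grt}. It follows that $\mF^g\GC\subset\mF^g\GC^{(2)}$ is a quasi-isomorphism for $\dd$ whenever $g\geq 2$.
\item[(C)] The complex $(\GC^{(2)},\dd)$ is acyclic \cite[Section 3]{KWZ}.
\item[(D)] The subcomplexes of $(\GC,\delta)$ spanned by the biconnected graphs \cite{CGV} and by the triconnected graphs \cite{Tri} are included quasi-isomorphically.
\item[(E)] Consider simple, at least trivalent, possibly disconnected graphs. Let $D_w\gamma$ be obtained by deleting the vertex $w$ and reconnecting its edges to the other vertices in all ways, discarding non-simple graphs. Set $D\gamma=\sum_w(-1)^{\mathrm{val}(w)}D_w\gamma$. Then, in our normalization,
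\[
D\delta-\delta D=2\nabla,\qquad D^2=0,
\]
see \cite[Section 3]{Z}. Clearly $D$ takes triconnected graphs to biconnected graphs, and biconnected graphs to connected graphs.
\end{enumerate}
The brackets in Theorem \ref{thm:brackets} are formed in $\GC^{(2)}$ and regarded as classes in $H(\GC_2)$ by means of (B).

\section{A weight system}
\subsection{Odd traces}
Consider the exterior algebra on symbols $\tau(P)$, where $P$ runs over the cyclic words in some alphabet, including the empty word $1$. The letters carry no signs, and we extend $\tau$ linearly to noncommutative polynomials. On monomials that contain each of two letters $a,b$ exactly once we define an odd operator $C_{ab}$ by
\[
C_{ab}\big(\tau(aP)\tau(bQ)M\big)=\tau(PQ)M,\qquad
C_{ab}\big(\tau(aPbQ)M\big)=\tau(P)\tau(Q)M .
\]

\begin{lemma}\label{lem:anticommute}
We have $C_{ab}=-C_{ba}$. For distinct letters $a,b,c,d$ we have $C_{ab}C_{cd}=-C_{cd}C_{ab}$.
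\end{lemma}
\begin{proof}
The first claim is immediate. So is the second if no word meets both $\{a,b\}$ and $\{c,d\}$. Up to symmetry five cases remain, in which $C_{cd}C_{ab}$ acts as follows:
\begin{align*}
\tau(aP)\tau(bQcR)\tau(dS)&\mapsto \tau(PQSR),\\
\tau(aP)\tau(bQcRdS)&\mapsto \tau(R)\tau(PQS),\\
\tau(aPcQ)\tau(bRdS)&\mapsto \tau(QR)\tau(PS),\\
\tau(aPcQbRdS)&\mapsto \tau(PSRQ),\\
\tau(aPbQcRdS)&\mapsto -\tau(P)\tau(R)\tau(QS).
\end{align*}
In each case the definition gives the opposite value for $C_{ab}C_{cd}$.
\end{proof}

For a single letter $x$ we obtain the exterior algebra
\[
A=\Lambda(o_0,o_1,o_2,\dots),\qquad o_l=\tau(x^l).
\]
The \emph{index} of a monomial $o_{l_1}\cdots o_{l_n}$ is $l_1+\dots+l_n$. We write $\partial_l$ for the odd derivation $\partial/\partial o_l$. For a polynomial $f$ in $n$ variables we define $o[f]\in A$ linearly by $o[x_1^{l_1}\cdots x_n^{l_n}]=o_{l_1}\cdots o_{l_n}$. This identifies the $n$-th exterior power with the antisymmetric polynomials in $n$ variables. Let $T_r$ be the even derivation of $A$ that corresponds to $\sum_i\partial_{x_i}^r$. For odd $a$ put
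\[
w_a=o\Big[\frac{(x_1-x_2)^a}{a!}\Big]=\sum_{l=0}^a(-1)^l\frac{o_{a-l}\,o_l}{(a-l)!\,l!}.
\]
Looking at the term $l=p$ we see that
\begin{equation}\label{equ:nonzero}
o_0o_1\cdots o_{p-1}\,w_N\neq 0\qquad\text{for odd } N\geq 2p+1 .
\end{equation}

\subsection{Hairy graphs}
A \emph{hairy graph} is a graph without self-edges, possibly disconnected or with multiple edges, together with some hairs attached to its vertices. Hairs count towards the valence. An orientation is an ordering of the set of all edges and hairs.

Let $H$ be a trivalent hairy graph. We use its half-edges and hairs as letters. For each letter $a$ we adjoin an odd variable $\theta_a$, and we put $\iota_a=\partial/\partial\theta_a$. To a vertex $v$ with letters $a,b,c$ we assign
\[
S_v=\theta_a\theta_b\theta_c\,\tau(a[b,c]).
\]
This element is even and symmetric in $a,b,c$. To a hair $a$ we assign the operator $O_a=\iota_a$, and to an edge $e$ with half-edges $a,b$ the operator $O_e=\iota_a\iota_bC_{ab}$. By Lemma \ref{lem:anticommute} the latter is symmetric in $a,b$, and all these odd operators anticommute. Hence
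\[
\tW(H,e_1\wedge\dots\wedge e_n)=O_{e_1}\cdots O_{e_n}\prod_vS_v
\]
is compatible with changes of orientation. It has parity $n$, contains no $\theta$, and contains each hair letter exactly once. The \emph{weight} $W(H)\in A$ is obtained by setting all hair letters equal to $x$. Its index is the number of hairs. If $H$ is not trivalent we set $W(H)=0$.

Three properties follow directly from the definition.
\begin{enumerate}
\item[(W1)] $\tW(H\sqcup H')=\tW(H)\tW(H')$ for the concatenated orientation.
\item[(W2)] Joining two hairs $a,b$ to an edge $e$, and replacing the orientation $a\wedge b\wedge\cdots$ by $e\wedge\cdots$, changes $\tW(H)$ to $C_{ab}\tW(H)$.
\item[(W3)] Setting one hair letter equal to $1$ annihilates $\tW(H)$, since $\tau([b,c])=0$. In particular $T_1W(H)=0$.
\end{enumerate}

For distinct hairs $a,b$, let $H_{ab}$ be obtained by attaching their free ends to a new vertex with one new hair, placed first in the ordering. For distinct hairs $a,b,c$, let $H_{abc}$ be obtained by attaching their free ends to a new trivalent vertex, keeping the ordering.

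\begin{lemma}\label{lem:weights}
The weight has the following properties.
\begin{enumerate}
\item[(a)] It vanishes on the sum of the three splittings of a $4$-valent vertex into two trivalent vertices (the IHX relation).
\item[(b)] For each hair $a$ we have $\sum_{b\neq a}W(H_{ab})=0$.
\item[(c)] We have $\sum_{\{a,b,c\}}W(H_{abc})=-\frac16T_3W(H)$. This is zero if $H$ has at most four hairs.
\item[(d)] For odd $n$, the $n$-gon with one hair at each vertex has weight $\pm n!\,w_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply the operator of the new edge first. The splitting $ab|cd$ then contributes $\pm\theta_a\theta_b\theta_c\theta_d\,\tau(a[b,[c,d]])$, with a universal sign. The sum over the cyclic permutations of $b,c,d$ vanishes by the Jacobi identity.

(b) Let $a',b',c$ be the letters at the new vertex. Up to a universal sign,
\[
\tW(H_{ab})=C_{a'a}C_{b'b}\big(\tau(b'[c,a'])\,\tW(H)\big).
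\]
The effect of $C_{b'b}$ is to substitute $[c,a']$ for $b$ in $\tW(H)$. Set $c$ and all hair letters other than $a$ equal to $x$. The sum over $b$ then applies the derivation $x\mapsto[x,a']$. Inner derivations annihilate cyclic words, so this is the same as substituting $-[a,a']$ for $a$. Finally $C_{a'a}\tau([a,a']P)=-2\tau(1)\tau(P)$. Thus the sum is a multiple of $\tW(H)$ with $a$ set to $1$, which vanishes by (W3).

(c) Let $a',b',c'$ be the letters at the new vertex. By definition
\[
\tW(H_{abc})=(K_{abc}+K_{acb})\tW(H),\qquad K_{abc}(M):=C_{a'a}C_{b'b}C_{c'c}\big(\tau(a'b'c')M\big).
\]
The even operator $K_{abc}$ depends only on the cyclic order of $a,b,c$, so we have to sum it over all cyclically ordered triples. It acts by
\begin{align*}
\tau(cR)\tau(bQ)\tau(aP)&\mapsto\tau(PQR), &
\tau(cRbQaP)&\mapsto-\tau(R)\tau(Q)\tau(P),\\
\tau(cR)\tau(aPbQ)&\mapsto\tau(Q)\tau(PR), &
\tau(cRaPbQ)&\mapsto-\tau(QPR).
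\end{align*}
Now set all remaining letters equal to $x$. If the three letters lie in three different words, the two cyclic orders cancel. The triples that meet exactly two given words $o_m o_l$ contribute
\[
lm\Big(\sum_{i=0}^{l-2}-\sum_{i=0}^{m-2}\Big)o_i\,o_{l+m-3-i}.
\]
This vanishes, since the remaining range of summation is symmetric under $i\mapsto l+m-3-i$. Within a single word $o_l$, the terms $\tau(R)\tau(Q)\tau(P)$ sum to a multiple of $\sum_{i+i'+i''=l-3}o_io_{i'}o_{i''}=0$. The terms $-\tau(QPR)$ sum to $-\binom l3o_{l-3}$. This proves the formula.

On polynomials in at most two variables $T_3$ is a multiple of $T_1$. By (W3), every monomial of $T_3W(H)$ therefore has at least three factors, and hence index at least $3$. So $T_3W(H)=0$ unless $H$ has at least six hairs.

(d) By (W1) and (W2), a path with $n$ vertices, a hair $x$ at each of them and two further hairs $a,b$ at its ends evaluates to $\pm\tau(a\,\mathrm{ad}_x^n(b))$. Applying $C_{ab}$ gives $\pm n!\,w_n$.
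\end{proof}

\subsection{Four maps on the graph complex}
For a vertex $v$ of a graph $\gamma$, let $\gamma_v$ be the hairy graph obtained by removing $v$, so that the edges at $v$ become hairs. For a hair $h$, let $\gamma_v\setminus h$ be obtained by moving $h$ to the first position and deleting it. For two vertices $v\neq w$ define $\gamma_{v,w}$ by removing both. If they are adjacent, the edge between them is moved to the first position and deleted. Let $n_w$ be the number of hairs of $\gamma_{v,w}$ that come from $w$. We define four linear maps $\GC\to A$ by
\begin{align*}
\Phi(\gamma)&=\sum_vW(\gamma_v), &
\Theta(\gamma)&=\sum_{(v,w)\text{ non-adjacent}}(-1)^{n_w}W(\gamma_{v,w}),\\
\Psi(\gamma)&=\sum_v\sum_hW(\gamma_v\setminus h), &
\Xi(\gamma)&=\sum_{(v,w)\text{ adjacent}}(-1)^{n_w}W(\gamma_{v,w}).
\end{align*}
The pairs $(v,w)$ are ordered. We call $v$ and $w$ the \emph{marked} vertices. The formulas also make sense for graphs that are disconnected or have bivalent vertices.

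Suppose that $\gamma$ has loop order $g$ and degree $k$, and that $\gamma_v$ is trivalent. Counting half-edges shows that
\begin{equation}\label{equ:count}
\text{$v$ has $g-k$ neighbors and $2k$ non-neighbors other than itself.}
\end{equation}
In particular $\Phi$ vanishes in negative degrees.

\begin{prop}\label{prop:identities}
Let $\gamma\in\GC$ have loop order $g$ and degree $k$, and let $\alpha,\beta\in\GC$ be homogeneous. Then
\begin{align}
\Phi(\delta\gamma)&=0, & \Phi(\nabla\gamma)&=0,\label{equ:Phi}\\
\Psi(\delta\gamma)&=-\tfrac16T_3\Phi(\gamma), & \Psi(\nabla\gamma)&=2k\,\Phi(\gamma),\label{equ:Psi}\\
\Xi(\delta\gamma)&=-\big(1+(-1)^{g-k}\big)\Phi(\gamma), & \Xi(\nabla\gamma)&=\Theta(\gamma),\label{equ:Xi}\\
\Theta(\delta\gamma)&=0, & \Phi(D\gamma)&=\Theta(\gamma),\label{equ:Theta}
\end{align}
and
\begin{equation}\label{equ:bracket}
\Psi([\alpha,\beta])=2(-1)^{|\alpha|}\sum_{l,m\geq1}lm\,o_{l+m-2}\;\partial_l\Phi(\alpha)\;\partial_m\Phi(\beta).
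\end{equation}
\end{prop}
\begin{proof}
We begin with $\nabla$. Both ends of the new edge have valence at least $4$. This gives $\Phi\nabla=0$. For $\Xi$ both ends must be marked, which gives $\Xi\nabla=\Theta$. For $\Psi$ one end must be $v$, and the new edge must be the deleted hair. By \eqref{equ:count} there are $2k$ choices for the other end.

Next consider $\delta$. The terms in which neither end of the new edge is marked sum to zero by Lemma \ref{lem:weights}(a). For $\Psi$ this includes the splittings of a $5$-valent vertex carrying the deleted hair, which give twice an IHX relation. The remaining terms are as follows.
\begin{itemize}
\item For $\Phi$, the new edge joins $v$ to a new trivalent vertex. If there are such terms for a given $v$, they sum to $\sum_{\{a,b\}}W((\gamma_v)_{ab})$. This is zero by Lemma \ref{lem:weights}(b).
\item For $\Psi$, the terms in which $h$ is an old edge vanish in the same way, with $\gamma_v\setminus h$ in place of $\gamma_v$. If $h$ is the new edge, its unmarked end is $4$-valent, and we obtain $\sum_{\{a,b,c\}}W((\gamma_v)_{abc})$ for each $v$ of valence at least $5$. Now apply both statements of Lemma \ref{lem:weights}(c).
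\item For $\Xi$ we include in $\delta$ the partitions with a part of size one. Suppose first that exactly one end of the new edge is marked. Then $v,w$ come from adjacent vertices of $\gamma$. Let $H=\gamma_{v,w}$, and let $\Sigma_{vv}$, $\Sigma_{vw}$, $\Sigma_{ww}$ be the sums of $W(H_{ab})$ over the unordered pairs of hairs coming from the indicated vertices. The contribution is $\pm(\Sigma_{vv}-\Sigma_{ww})$, since merging two hairs at $w$ lowers $n_w$ by one. It vanishes, because Lemma \ref{lem:weights}(b) gives
\[
2\Sigma_{vv}+\Sigma_{vw}=0=2\Sigma_{ww}+\Sigma_{vw}.
\]
If both ends are marked, they come from one vertex $u$ of $\gamma$. We may assume that $u$ has valence $s=g-k$, and the contribution is
\[
\sum_{i=1}^{s-1}(-1)^i\binom siW(\gamma_u)=-\big(1+(-1)^s\big)W(\gamma_u).
\]
\end{itemize}
This proves \eqref{equ:Phi}--\eqref{equ:Xi}. It follows that $\Theta\delta=\Xi\nabla\delta=-\Xi\delta\nabla$ is a multiple of $\Phi\nabla=0$.

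A term of $D_w\gamma$ is trivalent away from $v$ only if all edges of $w$ are reconnected to $v$. This requires $v$ and $w$ to be non-adjacent, and gives $\gamma_{v,w}$. The term is discarded if $v$ and $w$ have a common neighbor, but then $W(\gamma_{v,w})=0$ because $[x,x]=0$. Hence $\Phi D=\Theta$.

Finally consider $\Psi(\alpha\circ\beta)$, with $\beta$ inserted at the vertex $u$ of $\alpha$. Only one hair is deleted, so at most one edge of $u$ can be reconnected to an unmarked vertex. As $u$ has at least three edges, $v$ must be a vertex of $\beta$. The terms in which all edges go to $v$ depend only on $\alpha_u\sqcup\beta_v$, and cancel in the commutator. In the other terms, one hair $a$ of $\alpha_u$ is attached to a vertex of $\beta_v$, and the hair $h$ at this vertex is deleted. In effect $a$ and $h$ are joined to an edge. By (W1) and (W2) the value is $-C_{ah}\big(\tW(\alpha_u)\tW(\beta_v)\big)$, where the sign comes from moving $h$ past $a$. Summing over $a,h,u,v$ gives one half of the right-hand side of \eqref{equ:bracket}. That expression is graded antisymmetric in $\alpha,\beta$, so the term $\beta\circ\alpha$ gives the other half.
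\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:brackets}}

Both theorems will follow from the next statement.

\begin{prop}\label{prop:key}
Let $p\geq 1$ and $q=\binom p2$. Let $1\leq j_1<\dots<j_p$ with $2j_1>q$, and let $b\geq3$ be odd. Put
\[
k_0=\sum_{i=1}^p(4j_i-1),\qquad g_0=b+p,\qquad N=g_0-k_0+2q,
\]
and assume that $N\geq 2p+1$. Then there is an element $Y=Y_0+Y_1+\cdots\in\GC$, with $Y_i$ of loop order $g_0+i$ and degree $k_0-2i$, such that:
\begin{enumerate}
\item[(a)] $\delta Y_i+\nabla Y_{i-1}=0$ for $0\leq i<2j_1$, where $Y_{-1}=0$.
\item[(b)] Up to a nonzero factor, $Y_0$ represents $[L_{4j_1+1},[\dots,[L_{4j_p+1},\sigma_b]\dots]]$.
\item[(c)] $\Phi(Y_q)$ is a nonzero multiple of $o_0o_1\cdots o_{p-1}w_N$, and hence nonzero.
\end{enumerate}
\end{prop}

Note that $N$ is odd, so the last assertion is \eqref{equ:nonzero}. The proof occupies the next three subsections. Throughout we put $a_i=2j_i+1$ for $i\leq p$, and $a_{p+1}=b$.

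\subsection{A Maurer--Cartan element}
We first compute $\Phi(\sigma_a)$. By (D) and \eqref{equ:Phi} we may take $\sigma_a$ biconnected. This does not change the coefficient of the wheel, since every edge of the wheel lies in a triangle. By \eqref{equ:count}, the wheel is the only biconnected graph of degree $0$ and loop order $a$ that contributes to $\Phi$. By Lemma \ref{lem:weights}(d) we may thus rescale $\sigma_a$ so that
\[
\Phi(\sigma_a)=w_a .
\]

There is no cohomology in negative degrees, so $\sigma_a$ extends to a $\dd$-cocycle $\tilde\sigma_a\in\GC$ by terms of higher loop order with $2a$ edges. By (C) there is an element $\ell_a\in\GC^{(2)}$ with $2a-1$ edges and $\dd\ell_a=\tilde\sigma_a$. Its part of loop order one is a nonzero multiple of $L_{2a-1}$. Otherwise $\tilde\sigma_a$ would be $\dd$-exact in $\GC$ by (B), contradicting $\Phi\dd=0$.

Let $\eta_1,\dots,\eta_{p+1}$ be odd variables. We grade by the number of edges and count $\eta_i$ as $1-2a_i$ edges. For a nonempty set $I=\{i_1<\dots<i_r\}\subset\{1,\dots,p+1\}$ put $\eta_I=\eta_{i_1}\cdots\eta_{i_r}$ and $\nu(I)=a_{i_r}+r-1$. For disjoint $I,J$ we have
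\begin{equation}\label{equ:nu}
\nu(I)+\nu(J)\geq\nu(I\cup J)+2j_1 .
\end{equation}
Hence
\[
\mathfrak f=\bigoplus_I\eta_I\,\mF^{\nu(I)}\GC\quad\subset\quad\mathfrak f^{(2)}=\bigoplus_I\eta_I\,\mF^{\nu(I)}\GC^{(2)}
\]
are nilpotent dg Lie algebras with differential $\dd$. By (B) the inclusion is a quasi-isomorphism on each summand.

Put $u_i=\eta_i\ell_{a_i}$. Since $\eta_i^2=0$, the gauge action of $u_i$ on Maurer--Cartan elements of $\Lambda(\eta_1,\dots,\eta_{p+1})\otimes\GC^{(2)}$ is $m\mapsto m+[u_i,m]+\eta_i\tilde\sigma_{a_i}$. Starting from $0$ and applying $u_{p+1},u_p,\dots,u_1$ in this order, we obtain the Maurer--Cartan element
\[
m=\sum_{i_1<\dots<i_r}[u_{i_1},[\dots,[u_{i_{r-1}},\eta_{i_r}\tilde\sigma_{a_{i_r}}]\dots]]=\sum_I\eta_Im_I ,
\]
which lies in $\mathfrak f^{(2)}$. By the Goldman--Millson theorem \cite{DR}, a filtered quasi-isomorphism of nilpotent dg Lie algebras induces a bijection on gauge equivalence classes of Maurer--Cartan elements. We apply this to the filtration by $|I|$. Thus $m$ is gauge equivalent in $\mathfrak f^{(2)}$ to some
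\[
e=\sum_I\eta_Ie_I\in\mathfrak f,\qquad \dd e+\tfrac12[e,e]=0 .
\]
By \eqref{equ:nu}, the parts of $e_I$ and $m_I$ of loop order $\nu(I)$ differ by a $\delta$-coboundary. In particular $\Phi(e_{\{i\}})=w_{a_i}$.

We set $Y=e_{\{1,\dots,p+1\}}$. It has $2g_0+k_0$ edges and lies in $\mF^{g_0}$, and we have just seen that it satisfies (b). By \eqref{equ:nu} and the Maurer--Cartan equation, $\dd Y\in\mF^{g_0+2j_1}$. This is (a).

\subsection{The differential equation}
Let $e^{(k)}$ be the part of $e$ consisting of graphs of degree $k$, and put
\[
F(t)=\sum_{k\geq0}\Phi(e^{(k)})\,t^k .
\]
The part of degree $k$ of the Maurer--Cartan equation reads
\[
\delta e^{(k-1)}+\nabla e^{(k+1)}+\tfrac12\sum_{k'+k''=k}[e^{(k')},e^{(k'')}]=0 .
\]
We apply $\Psi$ and use \eqref{equ:Psi} and \eqref{equ:bracket}, extended over the $\eta_i$ by the Koszul sign rule. Since $e$ is odd, we get
\begin{equation}\label{equ:HJ}
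\dot F=\frac t{12}T_3F+\frac12\sum_{l,m\geq 1}lm\,o_{l+m-2}\,\partial_lF\,\partial_mF,
\qquad F(0)=\sum_{i=1}^{p+1}\eta_iw_{a_i},
\end{equation}
where the dot denotes $\partial/\partial t$. This and the following equations have unique solutions as power series in $t$.

Write $F=F^0+\eta_{p+1}G$, with $F^0$ and $G$ free of $\eta_{p+1}$. Up to sign, $\Phi(Y_q)$ is the coefficient of $\eta_1\cdots\eta_p\,t^{k_0-2q}$ in $G$. Consider the polynomial
\[
V(x)=\sum_l(\partial_lF^0)\,x^l ,
\]
whose coefficients are even. Let $\mD$ be the even derivation, linear over $t$ and the $\eta_i$, given by
\[
\mD o_m=\frac t{12}T_3o_m+m\,o[x^{m-1}V'(x)] .
\]
Taking the coefficient of $\eta_{p+1}$ in \eqref{equ:HJ} gives $\dot G=\mD G$ and $G(0)=w_b$. Applying $\partial_l$ to the equation for $F^0$ gives
\begin{equation}\label{equ:V}
\dot V=\mD V+\frac t{12}V'''+\frac12(V')^2,\qquad
V_0:=V|_{t=0}=-2\sum_{i=1}^p\sum_{l=0}^{a_i}\eta_i\frac{(-1)^lo_l}{l!}\frac{x^{a_i-l}}{(a_i-l)!}.
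\end{equation}
Here $\mD$ acts on the coefficients of the polynomial. Similarly, $G=o[f]$, where $f(x_1,x_2)$ is the solution of
\begin{equation}\label{equ:f}
\dot f=\mD f+\sum_{i=1}^2\Big(\frac t{12}\partial_{x_i}^3+V'(x_i)\partial_{x_i}\Big)f,\qquad f|_{t=0}=\frac{(x_1-x_2)^b}{b!}.
\end{equation}
Indeed, $o[f]$ satisfies the same equation and initial condition as $G$.

We now extract the leading part of these equations. Substitute $x_1=x+z/2$ and $x_2=x-z/2$, so that
\begin{align*}
\partial_{x_1}^3+\partial_{x_2}^3&=3\partial_x\partial_z^2+\tfrac14\partial_x^3,\\
V'(x_1)\partial_{x_1}+V'(x_2)\partial_{x_2}&=V'(x)\partial_x+V''(x)z\partial_z+\cdots.
\end{align*}
The omitted terms contain at least two more derivatives in $x$. Define the \emph{height} of a monomial additively, by giving $x,z,o_l,t,\eta_i$ the heights
\[
1,\quad 0,\quad l,\quad \tfrac12,\quad \tfrac32-a_i
\]
respectively. By induction on the power of $t$, the monomials of $V$ have height $\leq\frac32$ and those of $f$ have height $\leq0$. Moreover, each of them contains as many factors $o_l$ as factors $\eta_i$.

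Consider a monomial in the coefficient of $\eta_1\cdots\eta_p\,t^{k_0-2q}$ in $f$. Since $k_0=\sum_{i\leq p}(2a_i-3)$, the height bound says that its index plus its degree in $x$ is at most $q$. On the other hand it contains $p$ distinct factors $o_l$, so its index is at least $q$. Therefore
\begin{equation}\label{equ:extremal}
\text{this coefficient is $o_0\cdots o_{p-1}$ times a polynomial in $z$,}
\end{equation}
and it comes from the part of $f$ of height $0$.

From now on $V$ and $f$ denote the parts of height $\frac32$ and $0$. They satisfy
\[
\dot V=\mD_0V+\tfrac12(V')^2,\qquad
\dot f=\mD_0f+\Big(\frac t4\partial_x\partial_z^2+V'\partial_x+V''z\partial_z\Big)f,
\]
where $\mD_0o_m=m\,o[x^{m-1}V']$. The right-hand side of the first equation is quadratic in $V$. Hence $\eta_I$ occurs in $V$ only together with $t^{|I|-1}$. In such a monomial the index plus the degree in $x$ equals
\[
2+\sum_{i\in I}(a_i-2)\geq a_1 .
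\]
Let $\mathcal I$ be the ideal spanned by the monomials of index $\geq a_1-1=2j_1$. It follows that $\mD_0$ takes values in $\mathcal I$, and that $V$ is divisible by $x^2$ modulo $\mathcal I$. Since $q<2j_1$, the coefficient \eqref{equ:extremal} may be computed modulo $\mathcal I$. Writing $U=V'$, we are left with
\begin{equation}\label{equ:leading}
\dot U=UU',\qquad \dot f=\Big(\frac t4\partial_x\partial_z^2+U\partial_x+U'z\partial_z\Big)f,\qquad U|_{x=0}=0 .
\end{equation}

\subsection{Solution of the leading equation}
Put $y=x+tU$. The first equation in \eqref{equ:leading} is the inviscid Burgers equation, whose solution is characterized by $U=V_0'(y)$. In particular
\begin{equation}\label{equ:Burgers}
U'=V_0''(y)\,(1+tU').
\end{equation}
With $f=\sum_{n\geq0}f_nz^n/n!$, the second equation becomes
\[
\dot f_n=\frac t4\partial_xf_{n+2}+U\partial_xf_n+nU'f_n .
\]
We use the same formula, with initial value zero, to define $f_n$ for $n<0$. This does not affect the $f_n$ with $n\geq0$. The series $\hat f=\sum_nf_n\lambda^{-n}$ is then determined by $\hat f|_{t=0}=\lambda^{-b}$ and $\xi\hat f=0$, where $\xi$ is the vector field
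\[
\xi=\partial_t-\Big(\frac t4\lambda^2+U\Big)\partial_x+U'\lambda\partial_\lambda .
\]
We claim that $\hat f=\mu^{-b}$ with
\[
\mu=\lambda-\int_0^{t\lambda}V_0''\Big(y+\frac{t^2\lambda^2-\zeta^2}8\Big)\,d\zeta .
\]
The power $\mu^{-b}$ is defined because the integral is nilpotent. As $\mu|_{t=0}=\lambda$, it suffices to check that $\xi\mu=0$. From $\dot U=UU'$ we find
\[
\xi(y)=-\frac t4\lambda^2(1+tU'),\qquad \xi(t\lambda)=\lambda(1+tU').
\]
So $\xi$ annihilates $y+t^2\lambda^2/8$, and only the upper limit of the integral contributes. By \eqref{equ:Burgers},
\[
\xi\mu=U'\lambda-V_0''(y)\,\lambda(1+tU')=0 ,
\]
which proves the claim.

By \eqref{equ:extremal} we may set $x=0$, and then $y=0$. For $n\geq2$ we have
\[
\int_0^{t\lambda}\frac1{(n-2)!}\Big(\frac{t^2\lambda^2-\zeta^2}8\Big)^{n-2}d\zeta=\frac{(t\lambda)^{2n-3}}{4^{n-2}\,(2n-3)!!}.
\]
Inserting $V_0$ from \eqref{equ:V} we obtain, modulo $\mathcal I$,
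\[
\hat f|_{x=0}=\lambda^{-b}\Bigg(1+\frac2\lambda\sum_{i=1}^p\sum_{l=0}^{a_i-2}\eta_i\frac{(-1)^lo_l}{l!}\,
\frac{(t\lambda)^{2a_i-2l-3}}{4^{a_i-l-2}\,(2a_i-2l-3)!!}\Bigg)^{-b}.
\]
Note that $a_i-2\geq q\geq p-1$. The coefficient of $\eta_1\cdots\eta_p\,o_0\cdots o_{p-1}$ is thus a nonzero rational number times
\[
b(b+1)\cdots(b+p-1)\,\det\Big(\frac1{(2a_i-2l-3)!!}\Big)_{\substack{1\leq i\leq p\\0\leq l<p}}\;t^{k_0-2q}\,\lambda^{-N}.
\]
After multiplying the $i$-th row by $(2a_i-3)!!$, the entry in column $l$ is a polynomial in $a_i$ of degree exactly $l$. The determinant is therefore a nonzero multiple of the Vandermonde determinant of the distinct numbers $a_1,\dots,a_p$.

We conclude that the coefficient \eqref{equ:extremal} is a nonzero multiple of $o_0\cdots o_{p-1}z^N/N!$. Applying $o[-]$ gives (c), and Proposition \ref{prop:key} is proved. \qed

\subsection{Locating the classes}
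Let $Y$ be as in Proposition \ref{prop:key}. If $i<2j_1$ and $g_0-k_0+3i$ is even, then applying $\Xi$ to (a) and using \eqref{equ:Xi} gives
\begin{equation}\label{equ:descent}
\Theta(Y_{i-1})=2\,\Phi(Y_i).
\end{equation}
Also note that adding a $\dd$-coboundary to $Y$ affects neither (a) nor (c).

\begin{proof}[Proof of Theorem \ref{thm:brackets} and of Theorem \ref{thm:main}(i), (ii)]
For $p=1$ and $p=2$ the condition $2j_1>q$ always holds, and $N\geq2p+1$ is equivalent to $g_0-k_0\geq3$. This is the inequality on $b$ in Theorem \ref{thm:brackets}. If it fails, the class vanishes for degree reasons. So assume that it holds.

If $p=1$, then $\Phi(Y_0)\neq0$. If $p=2$, then $\Theta(Y_0)=2\Phi(Y_1)\neq0$ by \eqref{equ:descent}. Both $\Phi$ and $\Theta$ vanish on coboundaries, so in either case the cocycle $Y_0$ is nontrivial.

For $p=1$ the degree $k_0$ takes the values $3,7,11,\dots$, and for $p=2$ it takes the values $10,14,18,\dots$. As $b$ varies, $g_0-k_0$ takes all odd values $\geq3$.
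\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Take $p=3$ and $(j_1,j_2)=(2,3)$. Choose $j_3\geq4$ such that $k_0=k+4$, and put $b=k_0-2$. Then $g_0-k_0=1$ and $N=7$, so Proposition \ref{prop:key} applies.

We have $Y_0=0$ for degree reasons, so $Y_1$ is a $\delta$-cocycle. By (D) we may add a $\dd$-coboundary to $Y$ to make $Y_1$ biconnected. Then $DY_1\in\GC$, and by (E) the element
\[
Z=Y_2-\tfrac12DY_1
\]
is a $\delta$-cocycle, of degree $k$ and loop order $k+7$. By \eqref{equ:Theta} we have $\Theta(DY_1)=\Phi(D^2Y_1)=0$. Hence $\Theta(Z)=2\Phi(Y_3)\neq0$ by \eqref{equ:descent}, and $Z$ is nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
Take $p=4$ and $(j_1,j_2,j_3)=(4,5,6)$. Choose $j_4\geq7$ such that $k_0=k+4$, and put $b=k_0-7$. Then $g_0-k_0=-3$ and $N=9$. Thus $\Phi(Y_6)\neq0$, while $Y_0=Y_1=0$ for degree reasons.

The three groups in the statement are those in the bidegrees of $Y_2$, $Y_4$ and $Y_6$. Suppose that they all vanish. We use triconnectivity as in the proof of $d_5=0$ in \cite{Tri}. By adding $\dd$-coboundaries to $Y$ we arrange the following, one step after the other.
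\begin{itemize}
\item The cocycle $Y_2$ is zero.
\item The cocycle $Y_3$ is triconnected. This is possible by (D).
\item The cocycle $Y_4-\frac12DY_3$ is zero. Then $Y_4$ is biconnected.
\item $Y_5$ is biconnected. This is possible by (D), since $\delta Y_5=-\nabla Y_4$ is biconnected.
\end{itemize}
Now $DY_5\in\GC$. By (E) we have $D\nabla D=0$, and hence $D\delta Y_5=0$. It follows that $Y_6-\frac12DY_5$ is a cocycle, and by assumption it is a coboundary. Therefore $\Phi(Y_6)=\frac12\Theta(Y_5)$.

But the hairy graphs contributing to $\Theta(Y_5)$ have $15$ hairs. As this number is odd, the terms $(v,w)$ and $(w,v)$ cancel. So $\Phi(Y_6)=0$, which is a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}
\subsection{The loop order spectral sequence}
The filtration $\mF$ on $(\GC,\dd)$ gives the loop order spectral sequence of \cite{KWZ}. Its first page is $H(\GC,\delta)$, and its differential $d_r$ raises the loop order by $r$. Willwacher proved that $d_1=d_3=d_5=0$ \cite{Tri}, and Tomorad and \v Zivkovi\'c have since shown that cancellations occur only on even pages \cite{TZ}. Calculations in low loop order show that $d_2$ and $d_4$ are nonzero \cite{W11}. We find that all even pages occur.

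\begin{cor}\label{cor:sseq}
Let $j\geq1$ and let $b\geq4j+1$ be odd. Then $[\sigma_{2j+1},\sigma_b]$ is nonzero on the page $E_{2j}$. Up to a nonzero factor it is the image of $[L_{4j+1},\sigma_b]$ under $d_{2j}$. In particular $d_{2j}\neq0$ for all $j\geq1$, and the spectral sequence does not degenerate at any page.
\end{cor}
\begin{proof}
Take $Y$ as above for $p=1$ and $j_1=j$, and put $g=b+2j+1$. The Maurer--Cartan equation gives $\dd Y=\pm[e_{\{1\}},e_{\{2\}}]$. The leading term of this element has loop order $g$ and represents $\pm[\sigma_{2j+1},\sigma_b]$. It remains to show that its class on $E_{2j}$ is nonzero.

If not, there is an element $Y'\in\mF^{b+2}\GC$, with as many edges as $Y$, such that $Z=Y-Y'$ satisfies $\dd Z\in\mF^{g+1}$. Since $\dd Z$ has $2g$ edges, it lies in negative degrees. By \eqref{equ:Psi}, the parts $Z^{(k)}$ of degree $k$ then satisfy
\[
12(k+1)\,\Phi(Z^{(k+1)})=T_3\Phi(Z^{(k-1)})\qquad\text{for } k\geq0 .
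\]
As $\Phi(Z^{(-1)})=0$, we get $\Phi(Z^{(4j-1)})=0$. But $Z^{(4j-1)}=Y_0$, which contradicts Proposition \ref{prop:key}(c).
\end{proof}

\subsection{Trivalent graphs and diffeomorphisms of discs}
Let $\mathcal A_n$ be the space of connected trivalent graphs with $2n$ vertices and ordered edges, modulo the IHX relation. For $n\geq2$ it is isomorphic to $H^{n-2}(\GC_2^{(n+1)\lp})$, whether or not self-edges are allowed \cite{grt}. Watanabe \cite{Wat1,Wat2} proved that for even $d\geq4$
\[
\dim\pi_{(d-3)n}B\mathrm{Diff}_\partial(D^d)\otimes\Q\;\geq\;\dim\mathcal A_n .
\]
The case $g-k=3$ of Theorem \ref{thm:main} therefore gives the following.

\begin{cor}
Let $n\geq12$ be divisible by $4$, or let $n\geq5$ be congruent to $1$ modulo $4$. Then $\mathcal A_n\neq0$, and $\pi_{(d-3)n}B\mathrm{Diff}_\partial(D^d)\otimes\Q\neq0$ for all even $d\geq4$. In particular $\pi_nB\mathrm{Diff}_\partial(D^4)\otimes\Q\neq0$.
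\end{cor}

In \cite{W11} the dimension of the top degree cohomology in loop orders $13$ and $14$ is bounded above by $1$, and this bound is conjectured to be attained. The corollary confirms the conjecture:
\[
\dim H^{10}(\GC_2^{13\lp})=\dim H^{11}(\GC_2^{14\lp})=1 .
\]
Generators are $[L_5,[L_9,\sigma_{11}]]$ and $[L_{13},\sigma_{13}]$.

\subsection{Top weight cohomology of $\mathcal M_g$}
By the theorem of Chan, Galatius and Payne \cite{CGP}, the top weight quotient $\mathrm{Gr}^W_{6g-6}H^{4g-6-k}(\mathcal M_g;\Q)$ is dual to $H^k(\GC_2^{g\lp})$. Theorem \ref{thm:main}(i) and (ii) thus give top weight classes in about $g/4$ different degrees in each genus.

\begin{cor}
We have $\mathrm{Gr}^W_{6g-6}H^i(\mathcal M_g;\Q)\neq0$ in the following cases.
\begin{itemize}
\item $g$ is even, $i\equiv3\bmod4$, and $3g-3\leq i\leq4g-9$.
\item $g$ is odd, $i\equiv0\bmod4$, and $3g-3\leq i\leq4g-16$.
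\end{itemize}
\end{cor}

\end{document}
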